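\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\lcs}{\mathrm{lcs}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{Approximating RNA Folding of Compressed Strings\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study RNA folding of a string of length $N$ that is given by a grammar of size $n$. Every two letters have a nonnegative score, and the task is to pair up positions of the string, without crossings, so that the total score is as large as possible. The longest common subsequence (LCS) of two compressed strings is a special case. The length $N$ can be exponential in $n$. Both problems are then NP-hard, and the known approximation schemes take time $N^{\Omega(1)}$.

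We give a deterministic $(1-\eps)$-approximation that runs in time polynomial in $n$ and $1/\eps$, for every alphabet and every table of scores. For an alphabet of size $\sigma$ and integer scores up to $W$, the time is $n^2(\sigma\log(NW)/\eps)^{O(1)}$. For LCS we obtain the explicit bound $O(n^2\sigma^5\eps^{-7}\log^{10}N)$. The previous bound for LCS was $\tO(N^{2/3}n^{4/3})$, due to Ganesh, Kociumaka, Lincoln and Saha (SODA 2022).

Our algorithm stores certified boxes, a notion that Chakraborty, Das and Kouck\'y used for online pattern matching. We compute them at every scale of the grammar, and we align the boxes with the occurrences of rare letters.
\end{abstract}

\section{Introduction}

Long strings are often stored in compressed form, and one would like to analyse them without expanding them. The standard model is a \emph{straight-line program} (SLP), a context-free grammar that generates a single string. It captures Lempel--Ziv compression and many other schemes up to logarithmic factors~\cite{Ryt03}. An SLP of size $n$ may generate a string of length $N=2^{\Omega(n)}$. Hence an algorithm runs in polynomial time only if it avoids every fixed power of $N$.

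In this paper we study \emph{RNA folding} in this model. We are given a string $S$ over an alphabet $\Sigma$ of size $\sigma$, and a score $w(c,d)\in\{0,\dots,W\}$ for every ordered pair of letters. A \emph{folding} is a set of disjoint pairs of positions $(p,q)$, $p<q$, no two of which cross. Its \emph{weight} is the sum of the scores $w(S_p,S_q)$. We write $F(S)$ for the maximum weight of a folding. When complementary bases have score $1$, this is the classical base-pair maximization problem~\cite{NJ80}. Other scores give the longest well-parenthesized subsequence and the longest common subsequence. For the latter, take $S$ to be $X$ followed by the reverse of $Y$, write $Y$ in a primed copy of the alphabet, and give score $1$ exactly to the pairs $(c,c')$.

Exact answers are out of reach. Deciding whether one compressed string is a subsequence of another is already NP-hard~\cite{LL06}, and even PP-hard~\cite{Loh11}. Abboud, Backurs, Bringmann and K\"unnemann~\cite{ABBK17} showed that under the $k$-Clique conjecture, exact RNA folding needs time $N^{\omega-o(1)}$ even for highly compressible strings. Here $\omega$ is the exponent of matrix multiplication. Ganesh, Kociumaka, Lincoln and Saha~\cite{GKLS22} showed that approximation helps: for fixed $\eps$, they approximate the LCS within $1-\eps$ in time $\tO(N^{2/3}n^{4/3})$. This is still exponential in the size of the input. It remained open whether either problem has an approximation scheme that runs in polynomial time. We show that both do.

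\begin{theorem}\label{thm:fold}
There is a deterministic algorithm that, given an SLP of size $n$ for a string $S$ of length $N\ge2$, a score table $w$, and $0<\eps<1$, computes a number between $(1-\eps)F(S)$ and $F(S)$ in time $n^2\,(\sigma\log(NW)/\eps)^{O(1)}$.
\end{theorem}

We may assume $\sigma\le n$, and we always have $\log N=O(n)$. So this is a fully polynomial approximation scheme in the size of the compressed input. By the hardness results above, exact computation in polynomial time would imply $\mathrm P=\mathrm{NP}$. The exponent hidden in Theorem~\ref{thm:fold} is a large absolute constant. For common subsequences, a simpler form of the algorithm gives an explicit bound.

\begin{theorem}\label{thm:lcs}
There is a deterministic algorithm that, given SLPs of total size $n$ for strings $X$ and $Y$ of total length $N$, and $0<\eps<1$, computes a number between $(1-\eps)\lcs(X,Y)$ and $\lcs(X,Y)$ in time $O(n^2\sigma^5\eps^{-7}\log^{10}N)$.
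\end{theorem}

We borrow the notion of a certified box from the covering technique of Chakraborty, Das and Kouck\'y~\cite{CDK18}, which in turn extends the edit distance algorithm of~\cite{CDGKS18}. There an alignment is approximated by a chain of \emph{certified boxes}, that is, pairs of substrings with a proven bound on their cost. The corners of the boxes are aligned to a coarse grid. The saving comes from \emph{dense} substrings, which resemble many others. The online algorithm of~\cite{CDK18} stores a few representatives, each with a list of certified boxes, and it reuses that list whenever a similar substring arrives. Reuse is justified by the triangle inequality, at the price of a constant factor.

In a compressed string, every substring is a copy of one that lies across the split point of a grammar rule. So $O(n^2)$ lists serve all pairs of substrings. Since the copies are exact, we do not need the triangle inequality, and reuse costs nothing. This allows us to build such lists at all $O(\log N)$ levels of the grammar.

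The difficulty is to keep the lists short. If corners are aligned in proportion to length, the error is proportional to length too. That is useless when $F(S)$ is much smaller than $N$: all the pairs of an optimal folding may have one end in a tiny part of the string. We use two observations instead. First, if a box has value at most $v$, then every pair in it uses an occurrence of a \emph{rare} letter. We place our grid at quantiles of these occurrences, so that little weight can join any two blocks of the grid. Second, a single block may still carry most of the weight, by being paired with many other blocks. We show that, after a small loss, only constantly many blocks have to be split. The split points can then be found one after another by binary search. The second observation is where we use that pairs do not cross.

\subsection{Related work}

For explicit strings, RNA folding has a cubic-time dynamic program~\cite{NJ80}. Bringmann, Grandoni, Saha and Vassilevska Williams~\cite{BGSW19} gave the first truly subcubic algorithm, and Saha~\cite{Sah17} obtained additive error $\eps N$ in time $\tO(N^2/\eps)$. Das, Kociumaka and Saha~\cite{DKS22} carried the technique of~\cite{CDGKS18} over to the number of unpaired positions. Mao and Rubinstein~\cite{MR26} recently gave approximation schemes for LCS and edit distance that run in time $N^2/2^{\log^{\Omega(1)}N}$. An almost linear time scheme for edit distance followed~\cite{OAI26}. All of these algorithms work on the expanded string. Our theorems concern maximization. They give no multiplicative guarantee for the number of unpaired positions or for edit distance.

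For compressed strings, the exact LCS can be computed in time $\tO(nN)$~\cite{Tis15,HLLW13,Gaw12}, and this is optimal under the Strong Exponential Time Hypothesis~\cite{ABBK17}. These algorithms cut the dynamic programming table into boxes of few distinct types and process each type once. The closest work to ours is~\cite{GKLS22}, which combines such a decomposition with sparse sets of entry and exit points.

Several of our ingredients are standard. Working with substrings that cross the split point of a rule is the usual approach in compressed pattern matching~\cite{Lif07}. Storing, for each value, the shortest substring that attains it goes back to~\cite{HS77}. The bound on the LCS by letter frequencies is folklore; see, for example,~\cite{RS20}.

\section{Preliminaries}

We count arithmetic operations on numbers of $O(\log(NW/\eps))$ bits. Logarithms are binary.

\paragraph*{Foldings and pieces.}
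Two pairs $(p,q)$ and $(p',q')$ \emph{cross} if $p<p'<q<q'$. A pair $(p,q)$ \emph{encloses} the positions strictly between its ends. A pair is \emph{inside} an interval if both of its ends lie there, and it \emph{leaves} the interval if exactly one does. Deleting letters from a string cannot increase $F$.

\begin{proposition}\label{prop:planar}
Consider a folding and two disjoint intervals $Y$ and $Y'$.
\begin{enumerate}
\item[(a)] No pair inside $Y$ encloses an end of a pair that leaves $Y$.
\item[(b)] Order the pairs that leave $Y$ by their ends in $Y$. Those that join $Y$ to $Y'$ are consecutive in this order.
\end{enumerate}
\end{proposition}

\begin{proof}
In (a) the two pairs would cross. For (b), assume by symmetry that $Y'$ is to the right of $Y$. Let $(p_1,q_1)$ and $(p_3,q_3)$ join $Y$ to $Y'$, with $p_1<p_3$. Then $q_3<q_1$. A pair that leaves $Y$ from a position between $p_1$ and $p_3$ crosses neither of them. So its other end lies between $q_3$ and $q_1$.
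\end{proof}

A \emph{piece} consists of two disjoint intervals, which may be empty. Its \emph{value} is $F$ of the two substrings concatenated from left to right. A family of pieces is \emph{compatible} if all its intervals are disjoint and no two pieces interleave, that is, appear in the order first, second, first, second. Foldings of compatible pieces together form a folding. Hence their values sum to at most the value of the whole string.

\paragraph*{Straight-line programs.}
Each nonterminal $A$ has one rule, either $A\to a$ for a letter $a$, or $A\to A^-A^+$ for two earlier nonterminals. We identify a nonterminal with the string it generates. Its \emph{height} is the height of its parse tree, and is $0$ for a rule $A\to a$. For such a rule we let $A^-=A$ and let $A^+$ be empty.

Ganardi, Je\.z and Lohrey~\cite{GJL21} showed that an SLP of size $n$ can be converted in time $O(n)$ into an equivalent one of size $O(n)$ and height $O(\log N)$. We assume that this has been done, and we let $H=O(\log N)$, $H\ge1$, bound all heights. In time $O(n\sigma)$ we count the occurrences of every letter in every nonterminal. Then we can count the occurrences of a letter in an interval, or find its $i$-th occurrence from a given position in either direction, in time $O(H)$.

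\paragraph*{Boxes.}
Fix an ordered pair of nonterminals $(A,B)$, possibly equal. Its \emph{height} is the larger of their heights. Its four \emph{rays} are $A^-$, $A^+$, $B^-$ and $B^+$. We number the positions of a ray away from the split point of the rule. Thus $A^-$ and $B^-$ are read from right to left. The words ``first'' and ``after'' refer to this numbering, whereas ``left'' and ``right'' refer to the order in the string $AB$.

A \emph{box} is a vector $x=(x_1,x_2,x_3,x_4)$ of nonnegative integers, where $x_i$ is at most the length of ray $i$. Its $i$-th \emph{arm} consists of the first $x_i$ positions of ray $i$. The arms, read from left to right, spell a substring of $A$ followed by a substring of $B$. We write $F(x)$ for the value of this string. If $x'\le x$ in every coordinate, then $F(x')\le F(x)$. A \emph{certified box} is a pair $(x,\ell)$ with $\ell\le F(x)$.

\section{Approximate folding of a compressed string}\label{sec:outline}

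For every pair $(A,B)$ of positive height, the algorithm builds a list $\mathcal L(A,B)$ of certified boxes. It handles the pairs in order of increasing height.

The lists define an estimate $E(U,V)$ of $F(UV)$ for any two substrings $U$ and $V$, each specified by a nonterminal and an interval. To compute it, descend to the lowest nonterminal $A$ that contains the given occurrence of $U$. Then $U$ is a suffix of $A^-$ followed by a prefix of $A^+$. If $U$ is empty, let $A$ be any nonterminal of height $0$. Find $B$ for $V$ in the same way. Now $UV$ is the string of a box $x$ of $(A,B)$. If this pair has height $0$, then $|UV|\le2$ and we return $F(UV)$. Otherwise we return
\[
E(U,V)=\max\bigl(\{0\}\cup\{\ell : (x',\ell)\in\mathcal L(A,B),\ x'\le x\}\bigr).
\]

Let $\eta=1/\lceil 4H/\eps\rceil$. We will prove the following statement by induction on $h$.
\begin{quote}
$(I_h)$\quad If $U$ and $V$ are specified inside nonterminals of height at most $h$, then
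\[(1-4\eta h)\,F(UV)\le E(U,V)\le F(UV).\]
\end{quote}
Statement $(I_0)$ is immediate. The output of the algorithm is $E(S,V)$ with $V$ empty. By $(I_H)$, it has the accuracy claimed in Theorem~\ref{thm:fold}.

We use two more parameters. The constant $\kappa=1000$ bounds the number of pieces into which we cut a box. The integer $t=(c_1\sigma/\eta)^3$ controls the density of the grid, where $c_1$ is a sufficiently large integer constant.

\section{Covering phase}\label{sec:cover}

Let $(A,B)$ have height $h\ge1$. Its rays are empty or have height less than $h$. So $E$ is already available for any piece whose two intervals each lie within one ray. We run the steps below for every power of two $v$ with $1\le v\le 2NW$. The run for $v$ is responsible for the boxes with $v/2<F(x)\le v$. Put $\tau=v/t$.

\paragraph*{Placing the marks.}
A \emph{mark} is a boundary between two consecutive positions of a ray, or one of the two ends of the ray.

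\step{1} Consider each ordered pair of letters $(c,d)$ with $0<w(c,d)\le v$, and let $m=\lfloor v/w(c,d)\rfloor+1$. On each ray, and for both $(e,f)=(c,d)$ and $(e,f)=(d,c)$, define two \emph{rare sequences}:
\begin{itemize}
\item the first $m$ occurrences of $e$;
\item the first $m$ occurrences of $f$ after the $m$-th occurrence of $e$.
\end{itemize}
A sequence is shorter, or empty, if these occurrences do not all exist. Each of its entries has \emph{charge} $w(c,d)$. We do not write these sequences down.

\step{2} Place marks at both ends of every ray. For each rare sequence of charge $g>\tau$, place a mark immediately before and immediately after every entry. For each rare sequence of charge $g\le\tau$, place a mark after every $\lfloor\tau/g\rfloor$-th entry.

\smallskip
A ray has at most $4\sigma^2$ rare sequences. One of charge $g$ has at most $2v/g$ entries, so it contributes at most $4v/\tau=4t$ marks. The total number of marks is therefore at most $K=72\sigma^2t$.

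A \emph{block} is the interval between two consecutive marks of a ray. It is \emph{narrow} if it has one position, and \emph{wide} otherwise. A \emph{zone} is a nonempty union of consecutive blocks of one ray.

\paragraph*{Assembling boxes.}
We now combine estimates from lower heights into certified boxes for $(A,B)$.

\step{3} Enumerate all \emph{plans}. A plan is a sequence of at most $\kappa$ items, each of one of two types:
\begin{enumerate}
\item[(i)] one zone, or two disjoint zones;
\item[(ii)] a zone, a block outside it called the \emph{host}, and a \emph{target} $u\in[0,v]$ that is a multiple of $\eta v/\kappa$.
\end{enumerate}

\step{4} Turn the items of the plan into pieces, in order. An item of type (i) is a piece already. For an item of type (ii), call a position of the host \emph{free} if no earlier item of type (ii) has taken it. Let $e(y)$ be the estimate $E$ for the piece formed by the zone and the first $y$ free positions of the host.
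\begin{itemize}
\item If $e(0)\ge u$, set $y=0$.
\item Otherwise, if the estimate with all free positions is less than $u$, abandon the plan.
\item Otherwise, use binary search to find some $y$ with $e(y-1)<u\le e(y)$. This does not require $e$ to be monotone.
\end{itemize}
The item takes the first $y$ free positions. They form its piece together with its zone.

\step{5} If the pieces are not compatible, abandon the plan. Otherwise, let $x'$ be the smallest box that contains them, and let $\ell$ be the sum of their estimates. Add $(x',\ell)$ to $\mathcal L(A,B)$.

\subsection{Correctness of the covering algorithm}

The following lemma says that some plan has the right shape. We prove it in Section~\ref{sec:cut}.

\begin{lemma}\label{lem:cut}
Let $x$ be a box with $F(x)\le v$. Then $x$ contains a compatible family of at most $\kappa$ pieces whose values sum to at least $F(x)-\eta v$. Each piece consists of one zone, of two zones, or of a zone and a nonempty interval of one block, which we call a \emph{segment}. The segments that lie in a given block together form an initial interval of that block.
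\end{lemma}

\begin{lemma}\label{lem:cover}
Assume $(I_{h-1})$, where $1\le h\le H$, and let $(A,B)$ have height $h$. Every element of $\mathcal L(A,B)$ is a certified box. Moreover, for every box $x$ with $F(x)>0$, the list contains some $(x',\ell)$ with $x'\le x$ and $\ell\ge(1-4\eta h)F(x)$.
\end{lemma}

\begin{proof}
By $(I_{h-1})$, the estimate of a piece is at most its value. Step 5 checks compatibility, so $\ell\le F(x')$ for every box it outputs.

Now fix $x$ with $F(x)>0$. Scores are integers and $x$ has at most $2N$ positions, so one of our values $v$ satisfies $v/2<F(x)\le v$. Put $\alpha=1-4\eta(h-1)$. Take the family from Lemma~\ref{lem:cut}, and let $f_1,f_2,\dots$ be the values of its pieces. Each of them is at most $v$.

We turn this family into a plan. A piece without a segment becomes an item of type (i). A piece of value $f_i$ with a segment becomes an item of type (ii). Its host is the block of the segment, and its target $u_i$ is the largest multiple of $\eta v/\kappa$ that is at most $\alpha f_i$. Items with the same host are listed in the order of their segments along the ray.

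We claim that each item of type (ii) succeeds in Step 4, and takes no position after the end of its segment. Suppose this holds for the earlier items. Then the whole segment is still free. Let $y^*$ be the number of free positions of the host up to the end of the segment. For every $y\ge y^*$, the piece that defines $e(y)$ contains the original piece. Hence $e(y)\ge\alpha f_i\ge u_i$ by $(I_{h-1})$. So the plan is not abandoned. The value $y$ that is chosen is $0$ or has $e(y-1)<u_i$, and in both cases $y\le y^*$. This proves the claim.

The new segments lie in the same hosts and in the same order as the old ones, although some may be empty. A host is disjoint from all zones of the family, since zones consist of whole blocks and avoid the segments. So the new pieces are compatible. By the claim they lie in $x$. The estimate of the $i$-th piece is at least $\alpha f_i-\eta v/\kappa$. Step 5 therefore outputs a box $x'\le x$ with
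\[
\ell\ \ge\ \alpha\,(F(x)-\eta v)-\eta v\ \ge\ \alpha F(x)-2\eta v\ \ge\ (\alpha-4\eta)F(x).\qedhere
\]
\end{proof}

Together with the definition of $E$, Lemma~\ref{lem:cover} shows that $(I_{h-1})$ implies $(I_h)$.

\subsection{Time complexity of the covering algorithm}

\begin{claim}
All lists are built in time $n^2(\sigma\log(NW)/\eps)^{O(1)}$.
\end{claim}

\begin{proof}
There are $O(n^2)$ pairs of nonterminals and $O(\log(NW))$ values of $v$. Each mark is found by locating a constant number of letter occurrences, in time $O(H)$. An item is specified by at most four marks and a target. As $\kappa$ is a constant, there are $(K/\eta)^{O(1)}$ plans for each $v$. So every list has $(K/\eta)^{O(1)}\log(NW)$ elements, independently of the height. A plan needs $O(\log N)$ evaluations of $E$. Each evaluation descends the grammar and scans one stored list. Finally, $K/\eta=(\sigma\log N/\eps)^{O(1)}$.
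\end{proof}

This proves Theorem~\ref{thm:fold}, apart from Lemma~\ref{lem:cut}. If we store the pieces with each certified box, the lists also describe a folding whose weight is the output. The partner of a given position is found by following at most $H$ levels of pieces.

\section{Cutting a folding along the marks}\label{sec:cut}

Fix a box $x$ with $F(x)\le v$, and an optimal folding $M$ of $x$ in which all pairs have positive score. A \emph{cell} is the set of pairs of $M$ that join two given blocks, or that lie inside one given block. A cell is \emph{wide} if its blocks are wide. We will delete a few wide cells from $M$. We first show that this is cheap.

\begin{proposition}\label{prop:light}
Every wide cell has weight at most $8\sigma^2\tau$.
\end{proposition}

\begin{proof}
Consider a pair of $M$ with left letter $c$ and right letter $d$. We show that one of its ends is an entry of a rare sequence defined for $(c,d)$. We have $0<w(c,d)\le v$; let $m$ be as in Step 1. The box cannot contain $m$ occurrences of $c$ that are all to the left of $m$ occurrences of $d$. Otherwise, nesting them would give a folding of weight $m\,w(c,d)>v$.

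Suppose the two ends lie in different arms. Then the arm of the left end has fewer than $m$ occurrences of $c$, or the arm of the right end has fewer than $m$ occurrences of $d$. The corresponding end is among the first $m$ occurrences of its letter on its ray.

Suppose they lie in the same arm. Let $e$ be the letter at the end that comes first along the ray, and let $f$ be the other letter. If that end is among the first $m$ occurrences of $e$, we are done. Otherwise the other end comes after the $m$-th occurrence of $e$. The arm has fewer than $m$ occurrences of $f$ after that point, by the first paragraph. So the other end lies in the second sequence for $(e,f)$.

Thus every pair has an end whose charge, in some rare sequence, equals the score of the pair. A wide block contains no entry of charge greater than $\tau$. From each of the other sequences on its ray it contains total charge at most $\tau$. So its total charge is at most $4\sigma^2\tau$. A cell involves at most two blocks, and each position belongs to at most one pair.
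\end{proof}

A pair \emph{spans} a mark if its ends lie on different sides of it. The next proposition finds a mark that is cheap to cut at.

\begin{proposition}\label{prop:ear}
Let $\beta$ be to the left of $\beta'$, where both are wide blocks of one ray, and let $r\ge1$ be the number of marks between them. Consider any set of pairs of $M$ that have both ends in the blocks from $\beta$ to $\beta'$, inclusive. For one of the $r$ marks, all pairs of the set that span it belong to at most $1+\log r$ wide cells.
\end{proposition}

\begin{proof}
We use induction on $r$. Set aside the wide cell that joins $\beta$ to $\beta'$. If no remaining pair leaves $\beta$, take the mark at the right end of $\beta$. This covers the case $r=1$.

Otherwise, among the remaining pairs that leave $\beta$, take the one whose right end $q$ is rightmost. Its block $\gamma$ lies strictly between $\beta$ and $\beta'$. No remaining pair starts to the left of $\gamma$ and ends to the right of $\gamma$. Indeed, such a pair would contradict the choice of $q$ if it started in $\beta$, and it would cross the chosen pair otherwise.

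If $\gamma$ is narrow, then $q$ is its only position. So no remaining pair spans the mark at its right end, and we take that mark. If $\gamma$ is wide, one of the ranges from $\beta$ to $\gamma$ and from $\gamma$ to $\beta'$ has at most $r/2$ marks between its end blocks. A remaining pair that spans one of these marks has both ends in that range. Apply the induction hypothesis to the range. With the cell set aside, we get at most $2+\log(r/2)=1+\log r$ wide cells.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
We only consider blocks that meet the box. Such a block is \emph{incomplete} if it is not contained in the box. An incomplete block is wide, and it is the last block of its arm.

\smallskip\noindent\emph{Hubs and stretches.}
The pairs of $M$ that join two given distinct arms are nested. Call the innermost and the outermost of them \emph{extreme}. A block is a \emph{hub} if it is incomplete or contains an end of an extreme pair. There are at most $4+6\cdot4=28$ hubs. A \emph{stretch} is a maximal run of consecutive blocks of one arm that are not hubs. There are at most $32$ stretches, and each is a zone contained in the box. We call hubs and stretches \emph{parts}. Two distinct parts are \emph{linked} if a pair joins them.

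A narrow hub is an end of an extreme pair, so it is linked only with a hub. We claim that a stretch is linked with at most one other stretch.

Two stretches of the same arm are separated by a hub. That hub is not the last block of the arm, so it contains an end of a pair that leaves the arm. By Proposition~\ref{prop:planar}(a), the two stretches are not linked. Now let a pair join stretches $Y$ and $Y'$ in different arms. The two extreme pairs between these arms have ends in hubs $\beta_1$ and $\beta_2$ of the arm of $Y$, and $Y$ lies between these hubs. By Proposition~\ref{prop:planar}(b), every pair that leaves the arm from a block strictly between $\beta_1$ and $\beta_2$ goes to the arm of $Y'$. Such a pair is not extreme. Hence there is no hub strictly between $\beta_1$ and $\beta_2$, and $Y$ is the whole range between them. The same argument applies to $Y'$. So $Y$ determines the arm of $Y'$, and the two arms determine $Y'$. The claim follows.

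\smallskip\noindent\emph{Deleting cells.}
We make three rounds of deletions. In each round, links refer to the pairs that are still present.

First, delete every cell whose blocks are wide hubs, including the cells inside a single wide hub. These are at most $28^2$ wide cells.

Second, consider each wide hub $\beta$ and each stretch $Y$ linked with it. Take the leftmost and the rightmost block of $Y$ that are joined to $\beta$. For each of the two that is wide, delete the cell between it and $\beta$. These are at most $2\cdot28\cdot32$ wide cells.

Now every block of a stretch $Y$ is joined to at most one part other than $Y$. This is clear for a narrow block. A wide block that is still joined to a hub $\beta$ lies strictly between two blocks that were joined to $\beta$. By Proposition~\ref{prop:planar}(b), all pairs that leave $Y$ from it go to $\beta$. A block that is joined to no hub can only be joined to the one stretch linked with $Y$.

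Third, consider each stretch $Y$. By Proposition~\ref{prop:planar}(b), the pairs that leave $Y$ form at most $29$ consecutive groups, one for each linked part. Take two neighboring groups. Let $\beta$ be the rightmost block of $Y$ used by the left group, and $\beta'$ the leftmost block used by the right group. By the previous paragraph, $\beta$ is strictly to the left of $\beta'$. We cut $Y$ at a mark between them, chosen as follows.
\begin{itemize}
\item If $\beta$ is narrow, take the mark at its right end. Otherwise, if $\beta'$ is narrow, take the mark at its left end. By Proposition~\ref{prop:planar}(a), no pair inside $Y$ spans the chosen mark.
\item If both are wide, then by Proposition~\ref{prop:planar}(a), a pair inside $Y$ that spans a mark between them has both ends in the blocks from $\beta$ to $\beta'$. Take the mark given by Proposition~\ref{prop:ear}, and delete the pairs inside $Y$ that span it.
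\end{itemize}
This round deletes pairs from at most $32\cdot28\cdot(1+\log K)$ wide cells.

In total we have touched $O(\log K)$ wide cells. By Proposition~\ref{prop:light}, the deleted weight is $O(\sigma^2\log(\sigma t)\cdot v/t)$. This is at most $\eta v$ for $t=(c_1\sigma/\eta)^3$ and $c_1$ large enough.

\smallskip\noindent\emph{The pieces.}
Our zones are the narrow hubs and the intervals into which the stretches were cut. There are at most $28+32\cdot29\le\kappa$ of them. The remaining pairs that leave a zone all go to a single part. If that part is a stretch, they form one group there, so they go to a single zone.

No remaining pair has both ends in wide hubs. So every remaining pair with an end in a wide hub joins it to a zone. By Proposition~\ref{prop:planar}(b), the pairs that leave a wide hub form consecutive groups, one for each such zone. Starting from the first position of the hub, cut it immediately after each group. This gives one segment for each of these zones. The segments lie in the box and form an initial interval of the hub.

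Form a piece from each zone together with the zone or segment it is joined to, if there is one. Every remaining pair lies within one piece. So the values of the pieces sum to at least $F(x)-\eta v$. All the intervals are disjoint. Every piece with two nonempty intervals contains a pair of $M$ that joins them. If two pieces interleaved, two such pairs would cross. Hence the family is compatible.
\end{proof}

\section{Longest common subsequence}

We now prove Theorem~\ref{thm:lcs}. A common subsequence can be cut at a single point, so we can store the two halves of a box separately. This avoids the enumeration of plans. In this section, $\eta=1/\lceil 32H/\eps\rceil$.

Let $A$ be a nonterminal of $X$ and $B$ a nonterminal of $Y$, both of positive height. Draw $A$ horizontally and $B$ vertically, with both split points at $0$. A pair of substrings is a rectangle $[a,b]$ with lower left corner $a$ and upper right corner $b$. A common subsequence is a set of \emph{matches} in it, increasing in both coordinates. We write $\Lambda[a,b]$ for the length of a longest one.

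We define an estimate $E$ as before. If one of the two substrings has length at most one, we compute the answer exactly by counting letters. Otherwise we descend to the lowest nonterminals $A$ and $B$ that contain them, and use a table stored for $(A,B)$. In that case the rectangle contains the origin in its interior. The \emph{level} of $(A,B)$ is the sum of the two heights. We build the tables by increasing level, and show that at level $j$,
\begin{equation}\label{eq:lcs}
(1-16\eta j)\Lambda\le E\le\Lambda .
\end{equation}
Since $j\le2H$, this gives the required accuracy.

\paragraph*{The table.}
Do the following for each power of two $v\le2N$. On each ray, call the first $v$ occurrences of every letter \emph{rare}. If $\eta v<1$, place marks on both sides of each rare occurrence. Otherwise place a mark after every $\lfloor\eta v\rfloor$-th rare occurrence. Mark the ends of the rays too. This gives $K=O(\sigma/\eta)$ marks, and a wide block has at most $\eta v$ rare occurrences. The marks define a grid. A grid cell is \emph{wide} if its column and its row are both wide blocks.

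Call a grid vertex $z=(z_1,z_2)$ a \emph{pivot} if $z_1\ge0\ge z_2$ or $z_1\le0\le z_2$. In the first case, every rectangle with upper right corner $z$ lies in $A\times B^-$, and every rectangle with lower left corner $z$ lies in $A^+\times B$. The second case is symmetric. So all these rectangles have estimates from lower levels.

For each pivot $z$, consider the rectangles with upper right corner $z$. Choose an axis, a mark on that axis at which the rectangle starts, and a target $u\in\{0,\eta v,2\eta v,\dots,v\}$. Only the side length $y$ along the other axis is left to choose. Find it by binary search as in Step 4, and store the rectangle with the certified value $u$. Store nothing if the search is abandoned. Do the same, symmetrically, for the rectangles with lower left corner $z$.

To estimate $\Lambda[a,b]$, try every $v$ and every pivot $z$ in $[a,b]$. Among the rectangles stored for the upper right corner $z$, look at those whose chosen mark is the lowest mark of its axis within $[a,b]$. Take the largest certified value of one that is contained in $[a,z]$. Do the same for $[z,b]$, using the highest marks, and add the two values. Return the largest sum. This is never more than $\Lambda[a,b]$.

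\begin{lemma}
If \eqref{eq:lcs} holds at all levels below $j\le2H$, then it holds at level $j$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda[a,b]>0$, choose $v$ with $v/2<\Lambda\le v$, and fix an optimal set of matches. Every letter occurs at most $v$ times in one of the two substrings. So every match uses a rare occurrence, and a wide cell contains at most $2\eta v$ matches.

Among the cells that meet the interior of $[a,b]$, take a path from the lower left cell to the upper right cell that moves right or up and visits every cell containing a match. It crosses both axes. Assume by symmetry that it crosses the vertical axis first. Between the two crossings there is a cell that the path enters from the left and leaves upwards. This cell lies to the right of the vertical axis and below the horizontal axis. Choose $z$ as follows.
\begin{itemize}
\item If the cell is wide or contains no match, let $z$ be its upper left corner, and discard its matches.
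\item Otherwise, if its column is narrow, let $z$ be its upper right corner. No later match uses this column.
\item Otherwise its row is narrow, and we let $z$ be its lower left corner. No earlier match uses this row.
\end{itemize}
In each case $z$ is a pivot in $[a,b]$, and all remaining matches lie in $[a,z]$ or in $[z,b]$.

Let $a'$ be obtained by rounding both coordinates of $a$ up to marks. Then $a'\le z$. Discard the matches in $[a,a']$. If there are any, then neither coordinate of $a$ is a mark, so they lie in one wide cell. Since the matches are increasing, there cannot remain both a match to the left of $a'$ and a match below $a'$. So we can raise one coordinate of $a$ to that of $a'$ without losing any further match. Treat $b$ symmetrically.

We have lost at most $6\eta v$ matches. The rest lie in two rectangles of the forms examined by the query, with values $\Lambda_1+\Lambda_2\ge\Lambda-6\eta v$. Put $\alpha=1-16\eta(j-1)$, and let $u_i$ be the largest target not exceeding $\alpha\Lambda_i$. Every extension of the $i$-th rectangle along its free side has estimate at least $u_i$. As in the proof of Lemma~\ref{lem:cover}, the rectangle stored for $u_i$ therefore exists and is contained in the $i$-th rectangle. Hence
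\[
E\ \ge\ u_1+u_2\ \ge\ \alpha(\Lambda-6\eta v)-2\eta v\ \ge\ (\alpha-16\eta)\Lambda .\qedhere
\]
\end{proof}

It remains to bound the time. A query examines $O(\log N)$ values of $v$, $O(K^2)$ pivots and $O(1/\eta)$ targets. So it takes time $O(K^2\eta^{-1}\log N)$. A table has $O(K^3\eta^{-1}\log N)$ entries, and each entry needs $O(\log N)$ queries. The marks are found by binary search on letter counts, at lower cost. Over all $O(n^2)$ pairs, the total time is
\[
O(n^2K^5\eta^{-2}\log^3N)=O(n^2\sigma^5\eps^{-7}\log^{10}N).
\]
This completes the proof of Theorem~\ref{thm:lcs}.

\begin{thebibliography}{99}
\bibitem{ABBK17} A. Abboud, A. Backurs, K. Bringmann, M. K\"unnemann. Fine-grained complexity of analyzing compressed data: Quantifying improvements over decompress-and-solve. FOCS 2017.
\bibitem{BGSW19} K. Bringmann, F. Grandoni, B. Saha, V. Vassilevska Williams. Truly subcubic algorithms for language edit distance and RNA folding via fast bounded-difference min-plus product. \emph{SIAM J. Comput.}, 2019.
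\bibitem{CDGKS18} D. Chakraborty, D. Das, E. Goldenberg, M. Kouck\'y, M. Saks. Approximating edit distance within constant factor in truly sub-quadratic time. FOCS 2018.
\bibitem{CDK18} D. Chakraborty, D. Das, M. Kouck\'y. Approximate online pattern matching in sub-linear time. arXiv:1810.03551, 2018.
\bibitem{DKS22} D. Das, T. Kociumaka, B. Saha. Improved approximation algorithms for Dyck edit distance and RNA folding. ICALP 2022.
\bibitem{GJL21} M. Ganardi, A. Je\.z, M. Lohrey. Balancing straight-line programs. \emph{J. ACM}, 2021.
\bibitem{GKLS22} A. Ganesh, T. Kociumaka, A. Lincoln, B. Saha. How compression and approximation affect efficiency in string distance measures. SODA 2022.
\bibitem{Gaw12} P. Gawrychowski. Faster algorithm for computing the edit distance between SLP-compressed strings. SPIRE 2012.
\bibitem{HLLW13} D. Hermelin, G. M. Landau, S. Landau, O. Weimann. Unified compression-based acceleration of edit-distance computation. \emph{Algorithmica}, 2013.
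\bibitem{HS77} J. W. Hunt, T. G. Szymanski. A fast algorithm for computing longest common subsequences. \emph{Commun. ACM}, 1977.
\bibitem{Lif07} Y. Lifshits. Processing compressed texts: A tractability border. CPM 2007.
\bibitem{LL06} Y. Lifshits, M. Lohrey. Querying and embedding compressed texts. MFCS 2006.
\bibitem{Loh11} M. Lohrey. Leaf languages and string compression. \emph{Inf. Comput.}, 2011.
\bibitem{MR26} X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
\bibitem{NJ80} R. Nussinov, A. B. Jacobson. Fast algorithm for predicting the secondary structure of single-stranded RNA. \emph{Proc. Natl. Acad. Sci. USA}, 1980.
\bibitem{OAI26} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, \url{github.com/openai/math}, 2026.
\bibitem{RS20} A. Rubinstein, Z. Song. Reducing approximate longest common subsequence to approximate edit distance. SODA 2020.
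\bibitem{Ryt03} W. Rytter. Application of Lempel--Ziv factorization to the approximation of grammar-based compression. \emph{Theor. Comput. Sci.}, 2003.
\bibitem{Sah17} B. Saha. Fast \& space-efficient approximations of language edit distance and RNA folding: An amnesic dynamic programming approach. FOCS 2017.
\bibitem{Tis15} A. Tiskin. Fast distance multiplication of unit-Monge matrices. \emph{Algorithmica}, 2015.
\end{thebibliography}
\end{document}
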